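# Three-dimensional doubly periodic water waves on non-uniform shear flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth, truly three-dimensional, doubly periodic capillary–gravity waves bifurcating from non-uniform shear flows, including linear shear. The vorticity is neither small nor parallel to the velocity. The construction works for almost every pair of linear waves and every small amplitude. We also disprove the conjecture of Seth, Varholm, Wahlén and Weber that symmetric waves bifurcating from such flows stay two-dimensional beyond leading order. We show that the conjecture does hold when the linearized problem has no planar mode.

## 1. Introduction

### 1.1 The problem and earlier results

Let $g,\sigma,d>0$. A subscript $h$ denotes the horizontal part of a vector. Steady capillary–gravity waves solve

$$
\begin{aligned}
&(u\cdot\nabla)u+\nabla p+ge_3=0,\quad \operatorname{div}u=0 &&\text{in } -d<x_3<\eta(x_h),\\
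&u\cdot n=0&&\text{on both boundaries},\\
&p+\sigma\operatorname{div}\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)=0&&\text{on }x_3=\eta .
\end{aligned}\tag{1}
$$

Every shear flow $u=U(x_3)e_1$, $p=-gx_3$, $\eta=0$ is a solution. Throughout, $U$ is smooth and positive on a neighbourhood of $[-d,0]$.

A solution is *$\Gamma$-periodic* if its horizontal wave vectors lie in the lattice $\Gamma$. It is *truly three-dimensional* if $\eta$ is not constant in any direction. It is *symmetric* if $\Gamma$ is rectangular, $p$ and $\eta$ are even in $x_1$ and in $x_2$, and $u(R_jx)=(-1)^jR_ju(x)$ for $j=1,2$, where $R_j$ reflects $x_j$.

Irrotational doubly periodic waves were constructed by Reeder and Shinbrot [RS] and Craig and Nicholls [CN], and for $\sigma=0$ by Iooss and Plotnikov [IP]; see also [BBM]. With vorticity, two cases are known.

- **Beltrami flows**, treated by Lokharu, Seth and Wahlén [LSW] and continued globally by Hilder, To and Wahlén [HTW].
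- **Small vorticity**, where Seth, Varholm and Wahlén [SVW] obtained symmetric waves bifurcating from a uniform flow.

For non-constant $U$ the known results are negative. Wahlén [W] excluded three-dimensional waves with constant non-zero vorticity. Seth, Varholm, Wahlén and Weber [SVWW] proved that a $C^2$ curve of symmetric waves bifurcating from such a flow is two-dimensional to leading order. They conjectured that truly three-dimensional waves do not appear at higher order either. They also left open the existence of less symmetric waves and of Cantor families of symmetric ones.

### 1.2 Linear waves

Put $\rho=U^2$ and $t=z+d$. For $r>0$ let $\varphi_r(z)$ solve

$$(\rho^{-1}\varphi_r')'=r^2\rho^{-1}\varphi_r,\qquad \varphi_r(-d)=1,\quad\varphi_r'(-d)=0 .$$

Then $\varphi_r\ge1$ and $\varphi_r'\ge c_rt$ with $c_r>0$. Define

$$q_r=\frac{\varphi_r'}{\varphi_r},\quad E_r=\varphi_r'^2+r^2\varphi_r^2,\quad h_r=r^2+\frac{U'}{U}q_r,\qquad\text{so that}\quad E_r'=4\varphi_r\varphi_r'h_r. \tag{2}$$

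Dirichlet's principle gives

$$\frac{q_r(z)}{\rho(z)}=\min_{\psi(z)=1}\int_{-d}^z\rho^{-1}(\psi'^2+r^2\psi^2). \tag{3}$$

Hence $q_r(z)$ is comparable to $r\tanh(rt)$, and $\Theta(r)=(g+\sigma r^2)q_r(0)/\rho(0)$ is strictly increasing. The dispersion curve is

$$\mathcal C=\{k\ne0:\ k_1^2=\Theta(|k|)\}=\{\mathcal D=0\},\qquad \mathcal D(k)=\frac{k_1^2\rho(0)}{q_{|k|}(0)}-g-\sigma|k|^2 .$$

It is bounded. It contains arcs whenever $\Theta(r)<r^2$ for some $r$, for instance when $\sigma$ is small.

### 1.3 Results

**Theorem A (existence).** *Let $U'<0$ on $[-d,0]$. Let $k^1,k^2\in\mathcal C$ be linearly independent, put $\Gamma=\mathbb Zk^1+\mathbb Zk^2$, and assume:*

- *(A1) $\Gamma\cap\mathcal C=\{\pm k^1,\pm k^2\}$;*
- *(A2) $|k_1|\ge c|k|^{-3/2}$ for some $c>0$ and all $k\in\Gamma\setminus\{0\}$;*
- *(A3) $h_r>0$ on $[-d,0]$ for $r=|k^1|$ and $r=|k^2|$.*

*Fix $\tau_1,\tau_2\neq0$ and $m\in\mathbb N$. For every sufficiently small $\varepsilon>0$, problem (1) with constants $(g_\varepsilon,\sigma_\varepsilon)=(g,\sigma)+O(\varepsilon^2)$ has a $\Gamma$-periodic $C^\infty$ solution such that, in $C^m$,*

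$$\eta=\varepsilon\big(\tau_1\cos(k^1\cdot x_h)+\tau_2\cos(k^2\cdot x_h)\big)+O(\varepsilon^2),\qquad u=U(x_3)e_1+O(\varepsilon).$$

*Its Bernoulli function has no critical points. Modulo the periods, the Bernoulli surfaces are tori on which every streamline is dense.*

By Lemma 2.2, (A1) and (A2) hold for almost every pair on $\mathcal C$, and (A3) holds if $U''>-r^2U$. So **for every decreasing convex profile, linear shear included, almost every pair of linear waves gives truly three-dimensional nonlinear waves**. The strength of the shear is unrestricted.

The condition $U'<0$ describes a current that runs with the waves and increases towards the surface. Varying $(g,\sigma)$ means varying the Froude and Bond numbers. Rescaling lengths and velocities by factors $1+O(\varepsilon^2)$ restores the original $g$ and $\sigma$.

**Theorem B (the conjecture of [SVWW] is false).** *Let $U$ be any non-constant profile that is constant near $z=-d$. For every sufficiently small $\sigma>0$ there are $k,l>0$ with the following property. For each $n\geq2$ there is a $C^n$ family of symmetric, $(\frac k2\mathbb Z\times l\mathbb Z)$-periodic $C^n$ solutions of (1), parametrized by $(\varepsilon,\delta)$ near $0$. It equals the shear flow $U$ at $(0,0)$, and*

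$$\eta=\varepsilon\big(\cos kx_1+O(|\varepsilon|+|\delta|)\big),\qquad \partial_2\eta=-\varepsilon\delta\big(l\cos\tfrac{kx_1}2\sin lx_2+O(|\varepsilon|+|\delta|)\big).$$

Here $g,\sigma,d$ and the lattice are fixed along the family, and $U$ need not be monotone. The curve $\delta=\varepsilon$ satisfies the hypotheses of [SVWW] and is truly three-dimensional at order $\varepsilon^2$.

The planar mode $\cos kx_1$ cannot be dispensed with.

**Theorem C (rigidity).** *Let $U$ be non-constant, and let $\Gamma$ be a rectangular lattice containing no point of $\mathcal C$ with $k_2=0$. Then every symmetric $\Gamma$-periodic solution with $\|u-Ue_1\|_{C^8}+\|\eta\|_{C^8}$ sufficiently small is independent of $x_1$.*

No curve of solutions is assumed, so Cantor families are excluded as well.

The proof of Theorem A also applies to a prescribed boundary.

**Theorem D.** *Let $U'<0\le U''$ and let $\Gamma$ satisfy (A2). Let $\eta_1\not\equiv0$ be any smooth, even, $\Gamma$-periodic function with mean zero. For all small $\varepsilon>0$, the domain $\{-d<x_3<\varepsilon\eta_1\}$ carries a smooth $\Gamma$-periodic steady Euler flow $u=Ue_1+O(\varepsilon)$, tangent to the boundary, whose Bernoulli function has no critical points.*

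These flows are magnetohydrostatic equilibria in a slab, with nested pressure surfaces and irrational rotational transform. In this geometry Weitzner [We] obtained formal series. In the recent toroidal counterexamples to Grad's conjecture [GLT, La, EPP], the boundary is produced by the construction and is not prescribed.

We do not treat $\sigma=0$. Our existence theorems do not cover profiles with $U'(-d)>0$. In Theorems A and D we claim no regularity in $\varepsilon$.

### 1.4 Method

The linearization at a shear flow controls only derivatives along streamlines. The main observation is that the wave itself supplies a restoring force of order $\varepsilon^2$ across the Bernoulli surfaces. This force vanishes at the bed. Incompressibility compensates for that at a cost of $5/6$ of a derivative, and any cost below one derivative can be absorbed.

The quadratic form we use is that of the energy principle [BFKK], and its positivity is a criterion of Mercier type. Nash–Moser arguments based on coercive forms appear in [BW], for flows with inflow and outflow. They also appear in [EPP], for volume-preserving deformations of fields with constant slope and with no boundary condition on the displacement. We use approximate inverses as in [Z] and double commutators as in [KN]. The proof of Theorem B is a Lagrangian, rescaled version of Lortz's idea [Lo] of prescribing a relation between streamline invariants.

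## 2. Preliminaries

Let $\mathbb T$ be the period torus and $D=\mathbb T\times(-d,0)$, with coordinates $y=(s,y_2,z)$ and top $S=\{z=0\}$. We consider maps $X=\mathrm{id}+\xi$, where $\xi$ is periodic and $C^1$-small and $\xi_3=0$ on the bed. Then $X$ is a diffeomorphism onto a fluid domain as in (1). Write $J=DX$, and let $\kappa$ be the curvature term of (1), pulled back to $S$.

**Lemma 2.1.** *Let $\varrho>0$ be independent of $s$. Define $u\circ X=\sqrt\varrho\,X_s$ and $p\circ X=P-gX_3$. Then (1) is equivalent to*

$$\varrho J^TX_{ss}+\nabla P=0,\qquad \partial_s\det J=0,\qquad (P-gX_3+\sigma\kappa)|_S=0. \tag{4}$$

*Proof.* The field $u$ is tangent to both boundaries. Moreover $(u\cdot\nabla u)\circ X=\varrho X_{ss}$ and $(\operatorname{div}u)\circ X=\partial_s(\sqrt\varrho\det J)/\det J$. ∎

**Lemma 2.2.** *Almost every pair of points on the arcs of $\mathcal C$ is linearly independent and satisfies (A1) and (A2). If $U''>-r^2U$, then $h_r>0$.*

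*Proof.* The set $\mathcal C\cup\{0\}$ is the bounded zero set of a real-analytic function on $\mathbb R^2$. So it has zero area and contains no segment. Its arcs are $k=(\pm\sqrt{\Theta(r)},\pm\sqrt{r^2-\Theta(r)})$. For almost every pair, therefore, neither the two points nor the two tangents are parallel.

If $mn\ne0$, the map $(k^1,k^2)\mapsto mk^1+nk^2$ is a local diffeomorphism at such pairs, so the preimage of $\mathcal C$ is null. If $m\ge2$, the equation $\Theta(mr)=m^2\Theta(r)$ has only isolated solutions, since $\Theta\asymp r^3$ at infinity. This proves (A1). Condition (A2) holds because $k_1$ is analytic and non-constant on each arc, and almost every real number is Diophantine with exponent $3/2$.

Finally, $h_r(-d)=r^2$ and $q_r'=r^2-q_r^2+2q_rU'/U$. At a first zero of $h_r$ this gives $h_r'=q_r(r^2+U''/U)>0$, which is impossible. ∎

## 3. Proof of Theorems A and D

### 3.1 Setting

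The unknown is $w=(\xi,P,\hat g,\hat\sigma)$. By Lemma 2.1 it suffices to solve $F(w)=0$, where

$$F^1=\rho J^TX_{ss}+\nabla P,\qquad F^2=\det J-1,\qquad F^3=\big(P-(g+\hat g)X_3+(\sigma+\hat\sigma)\kappa\big)|_S .$$

We impose a parity under $y_h\mapsto-y_h$ on all unknowns and data: scalars and vertical components are even, and horizontal components are odd. The map $F$ preserves this parity.

In this section $\langle f\rangle$ is the mean over $\mathbb T$, and $\partial_s^{-1}f$ is the mean-zero primitive of $f-\langle f\rangle$. Let $\Lambda=(1-\Delta_h)^{1/2}$, with symbol $\Lambda_k$. Put

$$|f|_r=\|\Lambda^rf\|_{L^2}\quad(\text{on }D\text{ or }S),\qquad \|f\|_r=|f|_r+\|f\|_{H^{r/7}((-d,0);L^2(\mathbb T))}\quad(r\ge0).$$

Functions on $S$ are regarded as independent of $z$. After Seeley extension in $z$, the norm $\|\cdot\|_r$ has Fourier weight $(1+|k|+|k_3|^{1/7})^r$. The base of this weight is subadditive, and its power $-5$ is square integrable. The usual Fourier proofs therefore give the following facts.

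- The norms interpolate, and $\|f\tilde f\|_r\le C_r(\|f\|_r\|\tilde f\|_5+\|f\|_5\|\tilde f\|_r)$. Power series in small arguments obey the corresponding tame bound.
- The operators $\nabla_h$, $\partial_s^{-1}$ and $\partial_z$ lose $1$, $3/2$ and $7$ orders respectively, the second by (A2). Boundary traces lose at most $7$.
- For $r\ge7$, we have $\|f\|_r\le C_r(|f|_r+\|f_z\|_{r-7})$.

Define the smoothing $S_Tw$ as follows. Extend, cut off smoothly where the base weight exceeds $T$, restrict, and then subtract from $\xi_3$ its trace on the bed. This preserves the parity and the bed condition, and

$$\|S_Tw\|_{r+n}\le C_{r,n}T^{n+7}\|w\|_r\ \ (n\geq0),\qquad \|w-S_Tw\|_r\le C_{r,n}T^{7-n}\|w\|_{r+n}\ \ (n\ge7). \tag{5}$$

### 3.2 The formal solution

For $k\neq0$ define

$$H_0e^{ik\cdot y_h}=\rho^{-1}\nabla\Big(\frac{\rho(0)\varphi_{|k|}(z)}{\varphi_{|k|}'(0)}e^{ik\cdot y_h}\Big).$$

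This field is divergence free. Its vertical component is $e^{ik\cdot y_h}$ on $S$ and $0$ on the bed.

Let $\eta_1=\sum_j\tau_j\cos(k^j\cdot y_h)$. We seek a formal series $w=\sum_{n\ge1}\varepsilon^nw^{(n)}$ with

$$\xi^{(1)}=H_0\eta_1=:\rho^{-1}\nabla\phi,\qquad P^{(1)}=-\phi_{ss}.$$

At order $n\ge2$ we must solve

$$
\begin{gathered}
\rho\xi^{(n)}_{ss}+\nabla P^{(n)}=f^1,\qquad\operatorname{div}\xi^{(n)}=f^2,\\
P^{(n)}-(g-\sigma\Delta_h)\xi_3^{(n)}-(\hat g^{(n-1)}-\hat\sigma^{(n-1)}\Delta_h)\eta_1=f^3\quad\text{on }S,
\end{gathered}
$$

where the right sides are known trigonometric polynomials in $y_h$.

The zero mode has no horizontal part, by parity, and is solved by integration in $z$. For $k\ne0$ we have $k_1\ne0$. Once the Fourier coefficient $\omega_k$ of $\xi_3^{(n)}|_S$ is given, the first two equations are a uniquely solvable Neumann problem for that mode of $P^{(n)}$. In the last equation $\omega_k$ has coefficient $\mathcal D(k)$. By (A1), this determines $\omega_k$ unless $k=\pm k^j$.

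For $k=\pm k^j$ we set $\omega_k=0$ and solve for $\hat g^{(n-1)}$ and $\hat\sigma^{(n-1)}$. This is possible because $|k^1|\ne|k^2|$. Indeed, equality would give $k^1_1=\pm k^2_1$, contrary to (A2). Quadratic terms contain no modes $\pm k^j$, so $\hat g^{(1)}=\hat\sigma^{(1)}=0$.

The partial sums $w^{[L]}$ satisfy $\|F(w^{[L]})\|_0\le C_L\varepsilon^{L+1}$.

**Conventions.** The integer $\nu$ is independent of $r$ and $\varepsilon$, and will be enlarged finitely many times. A smooth $w$ is *admissible* if $\|w-w^{[2]}\|_\nu\le\varepsilon^2$. From now on $w$ is admissible and $\varepsilon$ is small. The symbol $O(\cdot)$ refers to a fixed, sufficiently high $C^m$ norm, and $c,C>0$ are independent of $\varepsilon$ and $w$.

We write $A\lesssim B$ if $A\le\varepsilon^{-C}B$, where this $C$ may also depend on the Sobolev index. Every coefficient below is built from $w$ by the operations of §3.1, so its $r$-norm is at most $C_r(1+\|w\|_{r+\nu})$.

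### 3.3 The linearized operator

Let $G=(\partial_iX\cdot\partial_jX)_{i,j\le2}$. Decompose

$$\partial_3X=\gamma_1\partial_1X+\gamma_2\partial_2X+N,\qquad N\perp\partial_1X,\ \partial_2X .$$

Define

$$
\begin{gathered}
a=J^TX_{ss},\qquad\Omega=J^TJ_s-J_s^TJ,\qquad\beta=\rho\,(\Omega_{13},\Omega_{23}),\qquad b=(N\cdot\partial_iX_s)_{i\le2},\\
\ell=-2G^{-1}b,\qquad \alpha=\rho|N|^2,\qquad K=\rho'b_1-\beta\cdot\ell .
\end{gathered}
$$

Since the bed is flat, **$b$, $\ell$ and $K$ vanish on the bed** for every admissible $w$.

For a vector field $\zeta$ put $\chi=\zeta_3$ and $\theta=\zeta_h+\gamma\chi$, and define

$$Q(\zeta)=\int_D\rho\,G(\theta_s+\ell\chi)\cdot(\theta_s+\ell\chi)+\alpha\chi_s^2+K\chi^2 .$$

Let $Q(\cdot,\cdot)$ be the associated symmetric bilinear form. Let $\mathcal Q$ be the associated differential operator, which is of second order and differentiates only in $s$.

**Lemma 3.1.** *If $\dot w=(J\zeta,\ \pi+\zeta\cdot\nabla P,\ \dot g,\ \dot\sigma)$, then*

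$$F'(w)\dot w=\big(-\mathcal Q\zeta+\nabla\pi,\ \ \operatorname{div}\zeta,\ \ (\pi-\mathcal B\chi-\dot gX_3+\dot\sigma\kappa)|_S\big)+\mathcal R. \tag{6}$$

*Here $\|\mathcal R\|_0\le C\|F(w)\|_\nu\|\zeta\|_\nu$, and $\mathcal B$ is a second-order operator on $S$ whose coefficients differ from those of $g-\sigma\Delta_h$ by $O(\varepsilon)$.*

*Proof.* We have $\dot F^2=\operatorname{div}\zeta+\operatorname{div}(F^2\zeta)$. The part $\zeta_h$ only reparametrizes the surface, so it contributes $\zeta_h\cdot\nabla_hF^3$ to $\dot F^3$. The contribution of $\chi$ defines $-\mathcal B\chi$.

Direct differentiation gives

$$\dot F^1=\rho(J^TJ\zeta_s)_s+\rho\Omega\zeta_s-\rho'\chi a+\nabla\pi+\big[(\zeta\cdot\nabla)F^1+(D\zeta)^TF^1\big].$$

The bracket goes into $\mathcal R$. Write $\equiv$ for equality up to terms linear in $F^1$. Since $\partial_s\Omega_{ij}=\partial_ja_i-\partial_ia_j$ and $\rho a=F^1-\nabla P$, we have

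$$\partial_s\Omega_{12}\equiv0,\qquad\beta_s\equiv-\rho'a_h .$$

The function $\Omega_{12}=\partial_2(\partial_1X\cdot X_s)-\partial_1(\partial_2X\cdot X_s)$ has mean zero, so applying $\partial_s^{-1}$ gives $\Omega_{12}\equiv0$. Hence, up to terms in $\mathcal R$, the first three terms of $\dot F^1$ are minus the operator of the form

$$\int_D\rho|J\zeta_s|^2+2\chi\,\beta\cdot\partial_s\zeta_h+\rho'a_3\chi^2 .$$

Inserting the decomposition of $\partial_3X$ into $\Omega_{i3}$ gives $\beta\equiv\rho G(\gamma_s+\ell)$. Also

$$|J\zeta_s|^2=GY\cdot Y+|N|^2\chi_s^2,\qquad Y=\partial_s\zeta_h+\gamma\chi_s .$$

Complete the square in $Y$, and integrate $-2(\beta\cdot\gamma)\chi\chi_s$ by parts. The squared vector is $Y+\rho^{-1}G^{-1}\beta\chi\equiv\theta_s+\ell\chi$. The remaining coefficient of $\chi^2$ is

$$\tilde K=\rho'a_3-\rho^{-1}\beta\cdot G^{-1}\beta+(\beta\cdot\gamma)_s\ \equiv\ \rho'(a_3-\gamma\cdot a_h)-\beta\cdot\ell=K. \tag{7}$$

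This proves (6). ∎

Each term dropped in (7) also contains a factor $\beta$ or $\gamma$, both of which are $O(\varepsilon)$. Since $F^1=O(\varepsilon^2)$, it follows that $K=\tilde K+O(\varepsilon^3)$.

### 3.4 Coercivity

Let $\mathcal V_n$ be the space of divergence-free $L^2$ fields with the above parity, with horizontal frequencies $|k|\le n$, and with $\chi=0$ on the bed. Such fields have no zero mode.

Put $V=V_\zeta=(\zeta_s,\chi)$. Then $Q(\zeta)=\int MV\cdot V$ for a symmetric matrix function $M$. This matrix differs by $O(\varepsilon)$ from that of $Q_0(\zeta)=\int\rho|\zeta_s|^2$.

**Lemma 3.2.** *For $\zeta\in\mathcal V_n$, uniformly in $n$,*

$$\varepsilon^{4/3}|V|_{-5/6}^2+\varepsilon^2|\sqrt t\,V|_0^2\le C\,Q(\zeta). \tag{8}$$

*Proof.* **The averaged potential.** Let $e=\langle|\xi^{(1)}_s|^2\rangle$ and $E=\rho^2e=\langle|\nabla\phi_s|^2\rangle$. Then $E$ is a positive combination of $E_{|k^1|}$ and $E_{|k^2|}$. By (2) and (A3), $E'\ge ct$.

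Integration by parts in $s$ gives

$$\langle a_3\rangle=-\tfrac12\partial_z\langle|X_s|^2\rangle=-\tfrac12\varepsilon^2e'+O(\varepsilon^3).$$

Since $\rho\xi^{(1)}$ is a gradient, $\beta=-\varepsilon\rho'\partial_s\xi_h^{(1)}+O(\varepsilon^2)$. So by (7),

$$\langle K\rangle=-\varepsilon^2\Big(\tfrac12\rho'e'+\frac{\rho'^2}{\rho}\langle|\partial_s\xi_h^{(1)}|^2\rangle\Big)+O(\varepsilon^3).$$

Put

$$v_1=\partial_s^{-1}K=\varepsilon\rho'\partial_s\xi_3^{(1)}+O(\varepsilon^2),\qquad v=v_1-\partial_s^{-1}(v_1^2/\alpha).$$

Integration by parts gives

$$\int\alpha\chi_s^2+K\chi^2=\int\alpha\Big(\chi_s-\frac v\alpha\chi\Big)^2+K_*\chi^2,\qquad K_*=K-v_s-\frac{v^2}\alpha .$$

By the choice of $v$,

$$K_*=\langle K\rangle-\langle v_1^2/\alpha\rangle+O(\varepsilon^3)=-\varepsilon^2\frac{\rho'E'}{2\rho^2}+O(\varepsilon^3).$$

The functions $v$, $K_*$ and $E'$ vanish on the bed, so the last error is at most $C\varepsilon^3t$. As $\rho'<0$, we get $K_*\ge c\varepsilon^2t$. Also $|v|+|\ell|\le C\varepsilon t$. Therefore

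$$|\theta_s|_0^2+|\chi_s|_0^2+\varepsilon^2|\sqrt t\,\chi|_0^2\le CQ(\zeta). \tag{9}$$

**Removing the weight.** The field $\theta$ is odd, so (A2) gives $|\theta|_{-3/2}\le C|\theta_s|_0$. From $\chi_z=-\operatorname{div}_h(\theta-\gamma\chi)$ we obtain

$$|\chi_z|_{-5/2}\le C\big(|\theta_s|_0+\varepsilon|\chi|_{-5/6}\big).$$

If $f(z)$ vanishes at the bed, splitting the integral at $t=\delta$ shows that

$$\int|f|^2\le\delta^{-1}\int t|f|^2+\delta^2\int|f'|^2\qquad\text{for every }\delta>0 .$$

Apply this to the $k$th mode of $\chi$ with $\delta=\varepsilon^{-2/3}\Lambda_k^{-5/3}$. Multiply by $\Lambda_k^{-5/3}$ and sum over $k$:

$$|\chi|_{-5/6}^2\le\varepsilon^{2/3}|\sqrt t\chi|_0^2+\varepsilon^{-4/3}|\chi_z|_{-5/2}^2\le C\varepsilon^{-4/3}Q(\zeta)+C\varepsilon^{2/3}|\chi|^2_{-5/6}.$$

Absorb the last term. Now (8) follows from (9) and $\partial_s\zeta_h=\theta_s-\gamma\chi_s-\gamma_s\chi$. ∎

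### 3.5 The linear problem

**Proposition 3.3.** *For smooth $f=(f^1,f^2,f^3)$, the system*

$$-\mathcal Q\zeta+\nabla\pi=f^1,\quad\operatorname{div}\zeta=f^2,\quad\chi|_{z=-d}=0,\quad(\pi-\mathcal B\chi-\dot gX_3+\dot\sigma\kappa)|_S=f^3$$

*has a smooth solution such that, for all $r\ge0$,*

$$\|\zeta\|_r+\|\pi\|_r+|\dot g|+|\dot\sigma|\lesssim \mathsf d_r:=\|f\|_{r+\nu}+\|w\|_{r+\nu}\|f\|_\nu .$$

*The required smallness of $\varepsilon$ does not depend on $r$.*

*Proof.* Subtracting $e_3\int_{-d}^zf^2$ from $\zeta$, we may assume $f^2=0$. Write $\omega=\chi|_S$. For large $n$ we seek $\dot g$, $\dot\sigma$ and $\zeta\in\mathcal V_n$, with $\omega$ free of the modes $\pm k^1,\pm k^2$, such that

$$Q(\zeta,\psi)-\int_S(\mathcal B\omega+\dot gX_3-\dot\sigma\kappa)\psi_3=\mathcal F(\psi):=\int_Sf^3\psi_3-\int_Df^1\cdot\psi\qquad\text{for all }\psi\in\mathcal V_n. \tag{10}$$

All estimates below are uniform in $n$. By (A2), $|\psi|_{r-2}\le C|V_\psi|_r$ on $\mathcal V_n$.

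**Step 1: existence.** By (8), $(\mathcal V_n,Q)$ is a Hilbert space. Let $\mathcal V_n^0$ be the subspace where $\omega=0$. Let $H\omega$ be the element with trace $\omega$ that is $Q$-orthogonal to $\mathcal V_n^0$. Define operators $\mathcal N$ and $\mathcal N_0$ on the traces by

$$\int_S\tilde\omega\,\mathcal N\omega=Q(H\omega,H\tilde\omega),\qquad\int_S\tilde\omega\,\mathcal N_0\omega=Q_0(H_0\omega,H_0\tilde\omega).$$

By (3), the operator $\mathcal N_0$ has symbol $k_1^2\rho(0)/q_{|k|}(0)$, and $|V_{H_0\omega}|_r\le C|\omega|_{r+1/2}$. Since $Q(H\omega)\le Q(H_0\omega)$, both operators are bounded from $H^{1/2}$ to $H^{-1/2}$, uniformly in $\varepsilon$.

Put $\psi=H_0\omega-H\omega\in\mathcal V_n^0$. Since $\rho H_0\omega$ is a gradient, $Q_0(H_0\omega,\psi)=0$. So (8) gives

$$Q(\psi)=(Q-Q_0)(H_0\omega,\psi)\le C\varepsilon|V_{H_0\omega}|_1|V_\psi|_{-1}\le C\varepsilon^{1/3}|\omega|_{3/2}\,Q(\psi)^{1/2}.$$

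As $Q(H\omega)=Q(H_0\omega)-Q(\psi)$, the symmetric operator $\mathcal N-\mathcal N_0$ has norm at most $C\varepsilon^{2/3}$ from $H^{3/2}$ to $H^{-3/2}$. By interpolation, its norm from $H^1$ to $H^{-1}$ is at most $C\varepsilon^{1/3}$.

Write $\zeta=\zeta^0+H\omega$ with $\zeta^0\in\mathcal V_n^0$. Then (10) splits into two equations. The first is $Q(\zeta^0,\cdot)=\mathcal F$ on $\mathcal V_n^0$, and the Riesz theorem solves it. The second is the projection onto the modes $0<|k|\le n$ of

$$(\mathcal N-\mathcal B)\omega-\dot gX_3+\dot\sigma\kappa=\mathcal F\circ H .$$

Regard the left side as a map of $(\omega,\varepsilon\dot g,\varepsilon\dot\sigma)\in H^1\times\mathbb R^2$ into $H^{-1}$. It lies within $C\varepsilon^{1/3}$ of

$$\mathcal D(-i\nabla_h)\,\omega-(\varepsilon\dot g-\varepsilon\dot\sigma\Delta_h)\eta_1 .$$

This map has a uniformly bounded inverse, because $|k^1|\ne|k^2|$ and $|\mathcal D(k)|\ge c|k|^2$ on the remaining non-zero modes. Hence (10) is solvable, and

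$$Q(\zeta)^{1/2}+|\omega|_1+|\dot g|+|\dot\sigma|\lesssim\|f\|_\nu. \tag{11}$$

**Step 2: horizontal derivatives.** Put $Y_r=|V|_{r-5/6}+|\sqrt tV|_r$. Since $\Lambda^r$ preserves $\mathcal V_n$, (8) gives $Y_r^2\lesssim Q(\Lambda^r\zeta)$. Let $r\ge1$. The standard commutator estimate and (11) give

$$\Big|\int_S\mathcal B\omega\,\Lambda^{2r}\omega-\int_S(\mathcal B\Lambda^r\omega)\,\Lambda^r\omega\Big|\lesssim|\omega|_{r+1}(|\omega|_r+\mathsf d_r).$$

The second integral is comparable to $|\omega|_{r+1}^2$, with constants independent of $r$.

Define a second divergence-free extension by

$$\mathcal Ee^{ik\cdot y_h}=\big(ik|k|^{-2}\mathsf m_k',\ \mathsf m_k\big)e^{ik\cdot y_h},\qquad \mathsf m_k(z)=(t/d)^2e^{|k|z}.$$

It satisfies $|t^{-1/2}V_{\mathcal E\omega}|_j\le C|\omega|_{j+1/2}$ for every real $j$. Therefore

$$|Q(\zeta,\mathcal E\Lambda^{2r}\omega)|\le C|\sqrt t\,MV|_{r-1/2}\,|\omega|_{r+1}\lesssim(Y_{r-1/2}+\mathsf d_r)|\omega|_{r+1}.$$

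Test (10) with $\mathcal E\Lambda^{2r}\omega$, and interpolate $|\omega|_r$ between $|\omega|_1$ and $|\omega|_{r+1}$. This yields

$$|\omega|_{r+1}\lesssim Y_{r-1/2}+\mathsf d_r. \tag{12}$$

Next, because $M$ is symmetric, we have (with normalized measure on $\mathbb T$)

$$Q(\zeta,\Lambda^{2r}\zeta)-Q(\Lambda^r\zeta)=\frac12\sum_{k,l}(\Lambda_k^r-\Lambda_l^r)^2\int\hat M_{k-l}\hat V_l\cdot\overline{\hat V_k}\,dz .$$

If $\Lambda_k$ and $\Lambda_l$ are within a factor $2$ of each other, the squared difference is at most $C_r|k-l|^2\Lambda_k^{r-1}\Lambda_l^{r-1}$. If $\Lambda_k>2\Lambda_l$, it is at most $C_r\Lambda_{k-l}^{r+2}\Lambda_k^{r-1}\Lambda_l^{-1}$. The remaining case is symmetric. By Young's inequality and (11), the absolute value of the sum is $\lesssim|V|_{r-1}(|V|_{r-1}+\mathsf d_r)$.

Testing (10) with $\Lambda^{2r}\zeta$ and using (12) now gives

$$Y_r\lesssim|V|_{r-1}+|\omega|_{r+1}+\mathsf d_r\lesssim Y_{r-1/6}+\mathsf d_r .$$

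Here we use that the loss $5/6$ in (8) is less than $1$. Interpolating $Y_{r-1/6}$ between $Y_0$ and $Y_r$ costs only a further power of $\varepsilon$, and gives $Y_r\lesssim\mathsf d_r$. After enlarging $\nu$, we have $|\zeta|_r+|\omega|_r\lesssim\mathsf d_r$.

A weak limit as $n\to\infty$ satisfies these bounds and solves (10) for all $\psi\in\bigcup_n\mathcal V_n$.

**Step 3: the pressure.** Put $Z=f^1+\mathcal Q\zeta$ and fix a mode $k\ne0$. Testing with horizontal fields orthogonal to $k$ shows that $\hat Z_{h,k}=ik\hat\pi_k$ for some function $\hat\pi_k(z)$. Next test with $(ik|k|^{-2}\mathsf m',\mathsf m)e^{ik\cdot y_h}$, for arbitrary $\mathsf m$ vanishing at the bed. This gives $\hat\pi_k'=\hat Z_{3,k}$ and the condition on $S$.

For $k=0$ we have $\langle Z_h\rangle=0$ by parity. We define $\langle\pi\rangle$ by $\langle\pi\rangle'=\langle Z_3\rangle$ and the condition on $S$. The system then holds, and $|\pi|_r\lesssim\mathsf d_r$.

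**Step 4: vertical derivatives.** The horizontal equations read $\partial_s[\rho G(\theta_s+\ell\chi)]=f_h^1-\nabla_h\pi$. Hence

$$\theta_s=(\rho G)^{-1}\big[\partial_s^{-1}(f_h^1-\nabla_h\pi)+\mathsf c(z)\big]-\ell\chi .$$

The condition $\langle\theta_s\rangle=0$ determines $\mathsf c$, because $\langle(\rho G)^{-1}\rangle$ is positive definite. Thus $\zeta_h=\partial_s^{-1}\theta_s-\gamma\chi$ is obtained from $W=(\chi,\pi)$ and $f^1$ by multiplications and horizontal Fourier multipliers of total order at most $4$.

The equations $\chi_z=-\operatorname{div}_h\zeta_h$ and $\pi_z=f_3^1+(\mathcal Q\zeta)_3$ then express $W_z$ through such operations of total order at most $6$. By induction on the number of $z$-derivatives, $W$ is smooth. Since $\partial_z$ has weight $7$, for $r\ge12$ we obtain

$$\|W\|_r\le C_r(|W|_r+\|W_z\|_{r-7})\lesssim\|W\|_{r-1}+\|w\|_{r+\nu}\|W\|_{11}+\mathsf d_r .$$

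First take $r=12$, and enlarge the index in the definition of admissibility so that the norm of $w$ appearing here is bounded. Interpolation then gives $\|W\|_{12}\lesssim\|f\|_\nu$ for the enlarged $\nu$. Inserting this and interpolating again gives $\|W\|_r\lesssim\mathsf d_r$ for all $r$. The bound for $\zeta_h$ follows from its formula. ∎

### 3.6 The iteration

Fix the final value of $\nu\ge16$, large also compared with the $m$ of Theorem A. Apply Lemma 3.1 and Proposition 3.3 with $f=-F(w)$. For each admissible $w$ they give a smooth $\dot w$, satisfying the parity and bed conditions, with

$$\|\dot w\|_r\lesssim\|F(w)\|_{r+\nu}+\|w\|_{r+\nu}\|F(w)\|_\nu,\qquad\|F(w)+F'(w)\dot w\|_0\lesssim\|F(w)\|_\nu^2 .$$

On the admissible set we also have $\|F(w)\|_r\le C_r(1+\|w\|_{r+\nu})$, and $F'$ and $F''$ are bounded from $\|\cdot\|_\nu$ to $\|\cdot\|_0$.

For an integer $A\ge3$ to be chosen, set

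$$T_j=\varepsilon^{-A(3/2)^j},\qquad w_0=w^{[20\nu A]},\qquad w_{j+1}=w_j+S_{T_j}\dot w_j .$$

We claim that every $w_j$ is admissible and that

$$\|F(w_j)\|_0\le T_j^{-20\nu},\qquad1+\|w_j\|_{51\nu}\le T_j^{5\nu}.$$

For any fixed $A$, this holds at $j=0$ when $\varepsilon$ is small.

Assume the claim up to $j$, and write $T=T_j$. Then $\|F(w_j)\|_{50\nu}\lesssim T^{5\nu}$. By interpolation, $\|F(w_j)\|_{2\nu}\lesssim T^{-19\nu}$ and $\|w_j\|_{2\nu}\lesssim T^\nu$. Hence $\|\dot w_j\|_\nu\lesssim T^{-18\nu}$ and $\|\dot w_j\|_{49\nu}\lesssim T^{5\nu}$. By (5) and Taylor's formula,

$$
\begin{gathered}
\|w_{j+1}-w_j\|_\nu\lesssim T^{-17\nu},\qquad1+\|w_{j+1}\|_{51\nu}\lesssim T^{7\nu+7},\\
\|F(w_{j+1})\|_0\lesssim T^{-38\nu}+T^{7-43\nu}+T^{-34\nu}\lesssim T^{-34\nu}.
\end{gathered}
$$

The implied factors $\varepsilon^{-C}$ do not depend on $j$ or $A$. Choose $A$ so that they are at most $T_0$. Then the increments are at most $T_j^{-16\nu}$, and their sum is at most $\varepsilon^3$. So $w_{j+1}$ is admissible. Since $T_{j+1}=T^{3/2}$, the induction closes.

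For any $r\ge2\nu$, the same estimates give

$$1+\|w_{j+1}\|_r\le C(r,\varepsilon)T_j^{2\nu+7}(1+\|w_j\|_r).$$

Since $\prod_{i<j}T_i\le T_j^2$, it follows that $\|w_j\|_r\le C'(r,\varepsilon)T_j^{5\nu}$. By interpolation, $\|w_{j+1}-w_j\|_{r/2}\le C''(r,\varepsilon)T_j^{-4\nu}$. So $w_j$ converges in $C^\infty$ to an admissible zero of $F$.

Lemma 2.1 now gives the solution and its expansion. The Bernoulli function $\frac12\rho|X_s|^2+P$ is independent of $s$. By (A2) the $s$-lines are dense in $\mathbb T$, so this function depends only on $z$. Its derivative is $\frac12\rho'+O(\varepsilon)<0$. This proves Theorem A. ∎

### 3.7 Proof of Theorem D

Replace $(\hat g,\hat\sigma)$ by a single scalar $\mu$, and replace $F^3$ by $(X_3-\varepsilon\eta_1(X_h)-\mu)|_S$. This map is tame by Moser's composition estimate on $\mathbb T$.

The formal series starts with $\xi^{(1)}=H_0\eta_1$. At order $n$, the mean-zero part is $\xi^{(n)}=\rho^{-1}(\partial_s^{-2}f^1+\nabla\phi^{(n)})$, where $\phi^{(n)}$ solves a Neumann problem with smooth data. The zero mode is found by integration, and $\mu^{(n)}$ absorbs its value on $S$.

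Lemma 3.2 is unchanged. Indeed, $E$ is a non-trivial non-negative combination of the $E_{|k|}$, and every $h_r$ is positive by Lemma 2.2.

The third component of (6) becomes $(1+O(\varepsilon))\chi-\dot\mu$. After reducing to $f^2=0$, choose $\dot\mu$ so that the prescribed trace $\omega$ has mean zero, and subtract $\mathcal E\omega$. Steps 1–4 then apply in $\mathcal V_n^0$, with all surface terms absent and with the normalization $\langle\pi\rangle(0)=0$.

The iteration is the same. Finally, $\det J=1$ and $\langle\eta_1\rangle=0$ force $\mu=0$ by comparison of volumes. ∎

## 4. Proof of Theorem B

In §§4–5, $\langle\cdot\rangle$ is the mean **in $s$ only**, $\partial_s^{-1}$ is defined accordingly, and wave vectors are denoted by $K$.

### 4.1 The lattice

We have $q_r(0)/r\to1$ as $r\to\infty$ [SVWW, Lemma 4.1]. For small $\sigma$, the equation $\Theta(r)=r^2$ therefore has a largest root $k$, and $\sigma k\to\rho(0)$ as $\sigma\to0$. For $r$ comparable to $k$ we have $\Theta(r)=(1+o(1))r^3/k$.

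Define $R$ by $\Theta(R)=k^2/4$. Then $R/k\to4^{-1/3}$, so $l=\sqrt{R^2-k^2/4}$ exceeds $k/3$ for small $\sigma$. Let $\Gamma=\frac k2\mathbb Z\times l\mathbb Z$. Since $\Theta$ is strictly increasing and $\Theta(r)>r^2$ for $r>k$,

$$\Gamma\cap\mathcal C=\{(\pm k,0),\ (\pm k/2,\pm l)\}. \tag{13}$$

On the support of $U'$ we have $q_k\asymp k$. So $h_k=k^2+O(k)>0$ everywhere, and $E_k'>0$ on $(-d,0]$. Put $B=2(\rho^{-1})'/E_k'$, which vanishes near the bed. By (2),

$$\rho|B|E_k=\frac{|U'|}{U}\,\frac{q_k^2+k^2}{q_kh_k}=O(1/k).$$

We fix $\sigma$ so small that, in addition,

$$\rho|B|E_k\le\frac1{20},\qquad\frac{g+\sigma k^2}{g+\sigma(k^2+l^2)}<\frac{19}{20}. \tag{14}$$

Next we perturb $\rho^{-1}$ by bump functions supported in an open interval $(-d,-d+t_0)$ on which $U$ is constant. By (3), the variation of $q_r(0)/\rho(0)$ is the integral of the perturbation against $E_r/\varphi_r(0)^2$. On that interval $E_r=r^2\cosh 2rt$, so $E_k$ and $E_R$ are linearly independent there. We therefore obtain a smooth family $\rho_\mu$, for $\mu$ near $0\in\mathbb R^2$, with $\rho_0=\rho$ and

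$$\mathcal D_\mu(k,0)=\mu_1,\qquad\mathcal D_\mu(k/2,l)=\mu_2 .$$

With $\varphi_r$ computed from $\rho_\mu$, put

$$f_K^\mu=\nabla\Big(\frac{\rho(0)\varphi_{|K|}(z)}{\varphi_{|K|}'(0)}\cos K_1s\,\cos K_2y_2\Big),\qquad f^\mu=f^\mu_{(k,0)}.$$

The function $E^\mu(z)=\langle|\partial_sf^\mu|^2\rangle$ is a positive multiple of $E_k$, so it has positive derivative on $(-d,0]$. Since $\rho_\mu$ is constant near the bed, there is a positive function $A_\mu(E)$, smooth in $(\mu,E)$, with

$$A_\mu(E^\mu(z))=1/\rho_\mu(z).$$

### 4.2 A formulation without loss of derivatives

Let $Z^m=\{f:\ f,f_{ss}\in H^m\}$, on $D$ or on $S$, and fix an integer $m\ge5$. All the spaces $Z^j$ used below are algebras.

The unknowns are a vector field $f\in Z^m$ and an even function $\bar\eta(y_2)\in H^{m-1/2}$. We require $f(R_jy)=R_jf(y)$, $\langle f\rangle=0$, and $f_3=0$ on the bed. Set

$$E=\langle|f_s|^2\rangle,\qquad\varrho=\frac1{A_\mu(E)},\qquad X=\mathrm{id}+\varepsilon\Big(A_\mu(E)f+\frac td\big(e^{z|\partial_2|}\bar\eta\big)e_3\Big).$$

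Then $X-\mathrm{id}\in Z^m$ and $\varrho X_{ss}=\varepsilon f_{ss}$.

The purpose of this ansatz is that the mean force is automatically a gradient. Indeed, integration by parts in $s$ gives

$$\langle J^Tf_{ss}\rangle=-\varepsilon\nabla\Pi_\mu(E),\qquad\Pi_\mu(E)=\int_0^E\Big(xA_\mu'(x)+\tfrac12A_\mu(x)\Big)dx .$$

Put $P=\varepsilon^2\Pi_\mu(E)-\varepsilon\partial_s^{-1}(X_s\cdot f_{ss})$. A curl-free field $v$ with $\langle v\rangle=0$ equals $\nabla\partial_s^{-1}v_1$. So (4) holds, and gives a symmetric solution, whenever

$$\mathcal G:=\Big(\partial_s^{-2}\operatorname{curl}(J^Tf_{ss}),\ \ \frac{\det J-\langle\det J\rangle}\varepsilon,\ \ \frac{(P-gX_3+\sigma\kappa)|_S}\varepsilon\Big)=0 .$$

Observe that $\operatorname{curl}(J^Tf_{ss})=\sum_j\nabla\partial_s^2f_j\times\nabla X_j\in H^{m-1}$. Hence $\mathcal G$ is smooth, including at $\varepsilon=0$, with values in $Z^{m-1}\times Z^{m-1}\times Z^{m-5/2}(S)$. As target we take the subspace with the induced symmetries in which the first component is divergence free and the first two have mean zero. At $\varepsilon=0$,

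$$\mathcal G=\big(\operatorname{curl}f,\ \ \operatorname{div}(A_\mu(E)f),\ \ -\partial_sf_1-(g-\sigma\Delta_h)(A_\mu(E)f_3+\bar\eta)\big).$$

For $f=f^\mu$ and $\bar\eta=0$ this equals $(0,0,\mu_1\cos ks)$.

Write $f=f^\mu+\tilde f$, with the normalization $\int_{\mathbb T}\tilde f_1(\cdot,-d)\sin ks=0$. Put $x=(\tilde f,\bar\eta,\mu_1)$ and regard $\mathcal G$ as a function of $(x,\mu_2,\varepsilon)$. Then $\mathcal G(0,\mu_2,0)=0$. Let $L_{\mu_2}=\partial_x\mathcal G(0,\mu_2,0)$. Explicitly,

$$
\begin{gathered}
L_0x=\big(\operatorname{curl}\tilde f,\ \ \operatorname{div}\mathcal A\tilde f,\ \ -\partial_s\tilde f_1-(g-\sigma\Delta_h)((\mathcal A\tilde f)_3+\bar\eta)+\mu_1\cos ks\big),\\
\mathcal A\tilde f=\rho^{-1}\tilde f+2A_0'(E^0)\langle f_s^0\cdot\tilde f_s\rangle f^0 .
\end{gathered}
$$

**Lemma 4.1.** *$L_0$ is Fredholm of index zero. Its kernel is spanned by $x_*=(f^0_{(k/2,l)},0,0)$. Its range does not contain $y_*=(0,0,\cos\frac{ks}2\cos ly_2)$.*

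*Proof.* The operator $\mathcal A$ preserves horizontal Fourier modes, and it equals $\rho^{-1}$ unless $|K_1|=k$. For $\tilde f=\nabla(\psi(y_2,z)\cos ks)$,

$$\mathcal A\tilde f=\rho^{-1}\tilde f+B\,\Xi\,\nabla(\varphi_k\cos ks),\qquad\Xi=\varphi_k'\psi_z+k^2\varphi_k\psi .$$

By (14) and Cauchy–Schwarz,

$$|B|\,\Xi^2\le\tfrac1{20}\rho^{-1}(\psi_z^2+k^2\psi^2). \tag{15}$$

*The index.* By the standard div–curl estimate in a slab, curl has a bounded right inverse from mean-zero divergence-free fields in $Z^{m-1}$ to tangential fields in $Z^m$. So it suffices to consider the last two components of $L_0$ on gradients $\tilde f=\nabla\phi$, where $\phi\in Z^{m+1}$ has mean zero and $\phi_z=0$ on the bed. The mean of the third component determines $\bar\eta$.

Apply $-(g-\sigma\Delta_h)^{-1}$ to the rest of the third component. Up to a compact term, we obtain

$$\phi\mapsto\big(\operatorname{div}\mathcal A\nabla\phi,\ (\mathcal A\nabla\phi)_3|_S\big)\in Z^{m-1}\times Z^{m-1/2}(S).$$

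For $|K_1|\ne k$ this is the Neumann problem for $\operatorname{div}(\rho^{-1}\nabla\,\cdot)$. For $|K_1|=k$ it is a scalar conormal problem in $(y_2,z)$, which is uniformly elliptic and coercive by (15). So the map is an isomorphism of the mean-zero spaces. The normalization removes one dimension and $\mu_1$ adds one. Hence the index is zero.

*The kernel.* Consider a mode $\phi=\psi(z)\cos K_1s\cos K_2y_2$ of a kernel element. There are three cases.

If $K_1\ne k$, then $\psi$ is a multiple of $\varphi_{|K|}$ and $\mathcal D(K)\psi=0$. By (13) this gives only $x_*$. The same computation on the mode $(k/2,l)$ shows that $y_*$ is not in the range.

If $K=(k,\lambda)$ with $\lambda\ge l$, multiplying the equation by $\psi$ and integrating gives

$$\int_{-d}^0\Big[\rho^{-1}\big(\psi'^2+(k^2+\lambda^2)\psi^2\big)+B\,\Xi^2\Big]dz=\frac{k^2\psi(0)^2}{g+\sigma(k^2+\lambda^2)} .$$

Let $I=\int\rho^{-1}(\psi'^2+k^2\psi^2)$. By (15), the left side is at least $\frac{19}{20}I$. By (3) and $\Theta(k)=k^2$, we have $I\ge k^2\psi(0)^2/(g+\sigma k^2)$. So (14) forces $\psi=0$.

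If $K=(k,0)$, then $\psi$ solves a regular second-order linear equation. The normalization and the bed condition give $\psi(-d)=\psi'(-d)=0$. Hence $\psi=0$, and then $\mu_1=0$. ∎

### 4.3 Bifurcation

On functions independent of $y_2$, the same proof shows that $L_0$ is an isomorphism. The implicit function theorem gives planar solutions $x_0(\mu_2,\varepsilon)$ with $x_0(\mu_2,0)=0$.

We have the identity $L_{\mu_2}(f^{(0,\mu_2)}_{(k/2,l)},0,0)=\mu_2y_*$. Differentiating at $\mu_2=0$ shows that $(\partial_{\mu_2}L)x_*$ equals $y_*$ modulo the range of $L_0$. This is the transversality condition of Crandall and Rabinowitz [CR]. Following them, consider

$$\delta^{-1}\mathcal G\big(x_0(\mu_2,\varepsilon)+\delta(x_*+\tilde x),\ \mu_2,\ \varepsilon\big)=0,$$

with $\tilde x$ in a closed complement of $x_*$. The left side extends smoothly to $\delta=0$ and vanishes at the origin. Its derivative in $(\tilde x,\mu_2)$ there is an isomorphism. So we obtain smooth solutions $(\tilde x,\mu_2)=O(|\varepsilon|+|\delta|)$.

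At $(\varepsilon,\delta)=0$ we have $X=\mathrm{id}$ and $\varrho=\rho$, which is the given shear flow. In general, $X$ differs from the planar map belonging to $x_0(\mu_2,\varepsilon)$ by

$$\varepsilon\delta\big(\rho^{-1}f^0_{(k/2,l)}+O(|\varepsilon|+|\delta|)\big).$$

The relation $\eta(X_h)=X_3$ on $S$ and its $y_2$-derivative now give the stated expansions. Taking $m$ large makes the Eulerian fields, in the flattened coordinates of [SVWW], jointly $C^{2n}$ in position and parameters. This proves Theorem B. ∎

## 5. Proof of Theorem C

Consider a symmetric solution near the shear flow, with period $\lambda_1$ in $x_1$. Since $u_1>0$, each streamline crosses the two symmetry planes $x_1=0$ and $x_1=\lambda_1/2$. It is invariant under both reflections, and hence periodic.

Define $\varrho(y_2,z)$ so that $\lambda_1/\sqrt\varrho$ is the travel time over one period along the streamline through $(0,\,y_2,\,z+t\,\eta(0,y_2)/d)$. Let $X(s,y_2,z)$ be the position on that streamline at time $s/\sqrt\varrho$. Then (4) holds, and $(X,\varrho)$ is $C^7$-close to $(\mathrm{id},\rho)$.

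Write $X=\mathrm{id}+\bar\xi+\xi$, where $\bar\xi$ is independent of $s$ and $\langle\xi\rangle=0$. We must show that $\xi=0$. Averaging (4) gives $\nabla\langle P\rangle=\frac12\varrho\nabla\langle|\xi_s|^2\rangle$. Taking the curl yields the exact identity

$$\nabla\varrho\times\nabla\langle|\xi_s|^2\rangle=0. \tag{16}$$

By Bernoulli's law, $P+\frac12\varrho|X_s|^2$ is independent of $s$. So the mean-zero parts of

$$\partial_s^{-2}\operatorname{curl}(\varrho J^T\xi_{ss}),\qquad\det J,\qquad\big(-\tfrac12\varrho|X_s|^2-gX_3+\sigma\kappa\big)|_S$$

all vanish. As in §4.2 with $m=5$, these parts define a smooth map of $(\xi,\bar\xi,\varrho)$. The map is zero whenever $\xi=0$.

Let $L$ be its $\xi$-derivative at the shear flow. In the variable $\tilde f=\rho\xi$, this is the operator of Lemma 4.1 with $\mathcal A=\rho^{-1}$, and without $\bar\eta$, $\mu_1$ or the normalization. By the same proof, $L$ is Fredholm. Its kernel is spanned by the fields $\rho^{-1}\nabla(\varphi_{|K|}\cos K_1s\cos K_2y_2)$ with $K\in\Gamma\cap\mathcal C$. By hypothesis we may take $K_1,K_2>0$. The values $K_1$ are then distinct, because $\Theta$ is strictly increasing.

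Suppose that a sequence of solutions with $\xi_j\ne0$ converges to the shear flow. Then $L\xi_j=o(\|\xi_j\|_{Z^5})$. Since $L$ is Fredholm, a subsequence of $\xi_j/\|\xi_j\|_{Z^5}$ converges in $Z^5$ to some non-zero $\xi_*\in\ker L$.

Identity (16) is homogeneous in $\xi$, so in the limit $U'\,\partial_2\langle|\partial_s\xi_*|^2\rangle=0$. Differentiating in $y_2$ at $y_2=0$ gives

$$U'\Phi=0,\qquad\Phi=\sum_Kc_K\big(\varphi_{|K|}'^2+(K_1^2-K_2^2)\varphi_{|K|}^2\big),$$

where the constants $c_K\ge0$ are not all zero.

We finish as in [SVWW, Lemma 5.1]. The derivative

$$\Phi'=4\sum_Kc_K\,\varphi_{|K|}\varphi'_{|K|}\big(K_1^2+q_{|K|}U'/U\big)$$

is positive just above the bed, and also at every interior zero of $U'$. Hence $\Phi\neq0$ just above the bed and in a punctured neighbourhood of each such zero. So the set $\{U'=0\}$ is non-empty, open and closed in $(-d,0)$. Then $U$ is constant, a contradiction. ∎
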